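\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\pp}{\mathsf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Sharp estimates along polynomial curves]{Sharp improving and restriction estimates\\ along polynomial curves in $\Z^d$\\ via Bombieri--Lang}
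\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every polynomial curve in $\Z^d$ of total degree at least four, we find the order of magnitude of all $\ell^p\to\ell^q$ norms of the Radon averages, and the exact range of boundedness of the fractional Radon transforms. We also obtain the discrete restriction conjecture for every polynomial curve, including Bourgain's $L^8$ conjecture for $(n,n^3)$. These results are deduced from the weak Bombieri--Lang conjecture over $\Q$, a proof of which was recently announced and which we use as a black box.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The $\ell^p\to\ell^p$ theory of discrete translation-invariant operators of Radon type is very complete for $1<p<\infty$. It includes singular integrals \cite{IW}, variational estimates \cite{MST}, and the endpoint jump inequalities of Mirek, Stein, and Zorin-Kranich \cite{MSZ}. In the $\ell^p\to\ell^q$ theory, which goes back to Stein and Wainger \cite{SW1}, sharp results have been confined to special mappings. This article treats general polynomial curves. The results are Theorem~\ref{thm:improving}, Corollary~\ref{cor:frac}, and Theorem~\ref{thm:restriction}. They rest on Theorem~\ref{thm:fibers}, which bounds the number of integer solutions of an arbitrary polynomial system by a volume.

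\subsection{Basic setup}
Let $P:\Z\to\Z^d$ be a non-constant polynomial mapping with integer coefficients. Let $k_1<\dots<k_r=k$ be the degrees of the non-constant polynomials in the linear span of its components. The \emph{total degree} of $P$ is
\[
D:=k_1+\dots+k_r.
\]
Thus $D=k$ for a single polynomial, $D=4$ for $(n,n^3)$, and $D=k(k+1)/2$ for the moment curve $(n,\dots,n^k)$. For $N\in\N$, $0<\lambda<1$, and finitely supported $f:\Z^d\to\CC$, put
\[
M_N^Pf(x):=\frac1N\sum_{n=1}^Nf(x-P(n)),\qquad
I_\lambda^Pf(x):=\sum_{n=1}^\infty\frac{f(x-P(n))}{n^\lambda}.
\]

We rely on the weak Bombieri--Lang statement.
\begin{enumerate}
\item[(BL)] \emph{If $V$ is a positive-dimensional variety of general type defined over $\Q$, then $V(\Q)$ is not Zariski dense in $V$.}
\end{enumerate}
As reported in \cite[Section 1]{HY2}, this is Theorem 1.1 of the preprint \cite{DW} of Davidson and Wooley, who derive it from a more general theorem announced in another recent preprint. We have not verified that proof, so we list (BL) as a hypothesis wherever it is needed. Our theorems are unconditional if the announced proof is correct. Everything else that we use is published or proved below.

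\subsection{Statement of the main results}
For $1\le p\le q\le\infty$, let
\[
\eta(p,q):=\min\Big\{D\Big(\frac1p-\frac1q\Big),\ \frac1p,\ \frac1{q'}\Big\}.
\]

\begin{theorem}\label{thm:improving}
Assume \textup{(BL)}, and let $D\ge4$. There are constants $c_P>0$ and $C_k<\infty$ such that, for all $1\le p\le q\le\infty$ and $N\in\N$,
\begin{equation}\label{eq:improving}
c_PN^{-\eta(p,q)}\le\|M_N^P\|_{\ell^p(\Z^d)\to\ell^q(\Z^d)}\le C_kN^{-\eta(p,q)}.
\end{equation}
The constant $C_k$ depends only on the degree of $P$.
\end{theorem}

There is no loss even at the critical exponents $p=q'=2-1/D$. The condition $D\ge4$ omits only the degree sets $\{1\}$, $\{2\}$, $\{3\}$, and $\{1,2\}$. As a consequence, the Stein--Wainger conjecture holds along all the other curves.

\begin{corollary}\label{cor:frac}
Assume \textup{(BL)}. Let $D\ge4$, $0<\lambda<1$, and $1\le p,q\le\infty$. Then $I_\lambda^P$ is bounded from $\ell^p(\Z^d)$ to $\ell^q(\Z^d)$ if and only if
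\begin{equation}\label{eq:frac}
\frac1p-\frac1q\ge\frac{1-\lambda}D,\qquad \frac1p>1-\lambda,\qquad \frac1q<\lambda.
\end{equation}
\end{corollary}

The second theorem is the discrete restriction conjecture for polynomial curves. Here $D$ is arbitrary.

\begin{theorem}\label{thm:restriction}
Assume \textup{(BL)}. For all $2\le q\le\infty$, $\eps>0$, $N\in\N$, and $a_1,\dots,a_N\in\CC$,
\begin{equation}\label{eq:restriction}
\Big\|\sum_{n=1}^Na_ne(\xi\cdot P(n))\Big\|_{L^q(\T^d)}
\le C_{k,\eps}N^\eps\big(1+N^{\frac12-\frac Dq}\big)\Big(\sum_{n=1}^N|a_n|^2\Big)^{1/2}.
\end{equation}
\end{theorem}

A sequence with one non-zero term and the constant sequence show that this is sharp up to $N^\eps$.

Both theorems come from the following principle, in which the mapping has no special structure. We write $\jb z:=(1+|z|^2)^{1/2}$.

\begin{theorem}\label{thm:fibers}
Assume \textup{(BL)}. Let $F:\A^s\times\A^l\to\A^r$ be a polynomial mapping and $T\subseteq\A^l$ a Zariski open set, both defined over $\Q$. Let $\alpha\ge0$, and suppose that
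\begin{equation}\label{eq:volume}
\int_{\CC^s}\jb z^{-2\alpha}e^{-\pi|F(z,t)|^2}\,dz<\infty\qquad\text{for every }t\in T(\CC).
\end{equation}
Then for every $\eps>0$ there are $C,\Delta\in\N$ with the following property. For each $t\in T(\Q)$ there is a non-zero $H\in\Z[x_1,\dots,x_s]$ of degree at most $\Delta$ such that, for all $h\in\Q^r$ and $N\in\N$,
\[
\#\{x\in\Z^s:\ |x|_\infty\le N,\ F(x,t)=h,\ H(x)\ne0\}\le CN^{\alpha+\eps}.
\]
\end{theorem}

In other words, away from a hypersurface, the exponent predicted by the singular integral is an upper bound, provided that the singular integral is computed over $\CC$. Constants obtained from (BL) are not effective.

\subsection{Historical background and some further results}
For $P(n)=n^2$, the range \eqref{eq:frac} was established in \cite{SW1,SW2,O,IW}. Pierce \cite{P} stated the conjecture for $n^k$ and related it to Hypothesis $K^*$ in Waring's problem. Han, Kova\v c, Lacey, Madrid, and Yang \cite{HKLMY} proved the upper bound in \eqref{eq:improving} for a single polynomial when $q=p'$ and $p>2-2/(k^2+k+1)$. Dendrinos, Hughes, and Vitturi \cite{DHV} conjectured it for general curves, up to a factor $N^\eps$, and proved subcritical cases. See \cite{DDL} for the paraboloid, \cite{G} for the moment curve, and \cite{HY1} for the cubes.

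The closest earlier works are \cite{DW} and \cite{HY2}. Davidson and Wooley deduced from (BL) the conclusion of Theorem~\ref{thm:fibers}, with $\alpha=0$, for one diagonal form $a_1x_1^k+\dots+a_kx_k^k$. Huang and Yu used this to prove Theorem~\ref{thm:improving} and Corollary~\ref{cor:frac} for $P(n)=n^k$. Starting from the same hypothesis, we pass from one diagonal form to arbitrary polynomial systems and from one monomial to arbitrary curves. We also obtain the restriction estimates, and uniformity in the coefficients.

For the moment curve, Theorem~\ref{thm:restriction} is unconditional. It is the weighted form of Vinogradov's mean value theorem, due to Bourgain, Demeter, and Guth \cite{BDG} and Wooley \cite{W1}. Those proofs use translation-dilation invariance, which the other curves lack. Sharp mean value estimates for some non-invariant families appear in \cite{W2,W3}. The best known test case is $(n,n^3)$. Here Bourgain \cite{B} proved \eqref{eq:restriction} for $q\le6$ and conjectured it for $q=8$. Hu and Li \cite{HL} proved it for $q\ge14$, and Hughes and Wooley \cite{HW} for $q\ge10$.

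\subsection{Applications}
Take $P(n)=\pm(n,n^k)$ or $P(n)=(-n,n^k)$ with $k\ge2$ in Theorem~\ref{thm:restriction}, and sum over dyadic blocks. Under (BL), this gives the critical periodic Strichartz estimate
\[
\Big\|\sum_{n\in\Z}\hat u(n)e(nx+n^kt)\Big\|_{L^{2k+2}(\T^2)}\lesssim_{k,\eps}\|u\|_{H^\eps(\T)}.
\]
For $k=3$ it is the $L^8$ estimate for the Airy equation.

With $a_n=1$, Theorem~\ref{thm:restriction} is the main conjecture for mean values of Weyl sums for an arbitrary system of polynomials in one variable. Above the critical exponent the loss can be removed.

\begin{corollary}\label{cor:mean}
Assume \textup{(BL)}, and let $D\ge2$ and $2D<q<\infty$. Then
\[
\int_{\T^d}\Big|\sum_{n=1}^Ne(\xi\cdot P(n))\Big|^q\,d\xi\lesssim_{k,q}N^{q-D}.
\]
\end{corollary}

There is also an off-diagonal companion to the inequalities of \cite{MSZ}. Let $H_n^Pf(x):=\sum_{0<|j|\le n}f(x-P(j))/j$.

\begin{corollary}\label{cor:jump}
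Assume \textup{(BL)}. Let $D\ge4$ and $1\le p<q\le\infty$, and let $T_n$ stand for $M_n^P$ or for $H_n^P$. Then
\[
\Big\|\sum_{n\ge N}|T_{n+1}f-T_nf|\Big\|_{\ell^q}\lesssim_{k,p,q}N^{-\eta(p,q)}\|f\|_{\ell^p}.
\]
\end{corollary}
The sum on the left dominates the jump quantities $\lambda N_\lambda(T_nf:n\ge N)^{1/2}$ of \cite{MSZ}, and all variations with exponent at least $1$.

\subsection{Overview of the paper and methods}
Section~\ref{sec:fibers} contains the proof of Theorem~\ref{thm:fibers}. We say that an affine variety has order $\alpha$ if it carries a top-degree form that is square integrable against $\jb z^{-2\alpha}$. The argument combines four properties.
\begin{enumerate}
\item A variety of order $-1$ is of general type.
\item Non-negative orders add under products.
\item Passing to a level set of a general polynomial of degree $A$ lowers the order by $A$. Only $O(N^A)$ level sets contain integer points of size $N$.
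\item The order is inherited by covering families of subvarieties.
\end{enumerate}
By (1) and (3), a variety of order $\alpha\ge0$ has $O(N^{\alpha+2})$ generic integer points. By (2), the excess $2$ becomes $2/\nu$ on taking $\nu$-fold products. Property (4) allows an induction that disposes of the non-generic tuples.

The use of fibered powers to obtain uniformity is due to Caporaso, Harris, and Mazur \cite{CHM} and Abramovich and Voloch \cite{AV}. We know \cite{DW} through the account in \cite{HY2}. An exponent of the form $2/\nu$ also appears there, which suggests a similar passage to products, and we claim no priority for that device.

In Section~\ref{sec:volume} we verify \eqref{eq:volume} for sums of points on a curve. This is a complex version of the count used for Tarry's problem in \cite[Chapter 1]{ACK}. Section~\ref{sec:radon} contains the proofs of the remaining results. For restriction we use a dichotomy in the style of Bourgain and Guth \cite{BG}. For the averages we count alternating walks, following Christ \cite{C} and, more closely, \cite{HY2}, from which we also take the scheme for reaching the endpoint. That scheme needs a major arc estimate that is uniform in the coefficients, which we prove in Appendix~\ref{sec:weyl}.

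\subsection{Notation}
We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. In Section~\ref{sec:radon} and the appendix, implicit constants may depend on $k$, $\eps$, and the exponents, but on the coefficients of the curve only where indicated. We put $e(y)=e^{2\pi iy}$ and $\hat f(\xi)=\sum_xf(x)e(\xi\cdot x)$, and $\|y\|$ is the distance from $y\in\R$ to $\Z$. On $\CC^s$, $dz$ is Lebesgue measure and $\xi\cdot z=\sum_i\xi_iz_i$. The letter $\pp$ denotes a prime.

\section{Integer points in algebraic families: general theory}\label{sec:fibers}
In this section, closed sets are Zariski closed and defined over $\Q$. If such a set is irreducible over $\Q$ but not over $\CC$, its rational points lie in its singular locus. Hence, in the Noetherian inductions below, it suffices to treat geometrically irreducible sets.

\subsection{Families and their order}
A \emph{family} is a geometrically irreducible closed set $X\subseteq\A^s\times\A^m$, with points written $(x,b)$. Its \emph{base} $B$ is the closure of its projection to $\A^m$. Its fibers are denoted by $X_b\subseteq\A^s$, and its \emph{relative dimension} is $\dim X-\dim B$. For $Z\subseteq\A^s\times\A^m$ and $b\in\Q^m$, let
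\[
Z_b(N):=\{x\in\Z^s:\ |x|_\infty\le N,\ (x,b)\in Z\}.
\]
A rational top-degree form $\omega$, locally $g\,dz_1\wedge\dots\wedge dz_j$, defines a measure $|\omega|^2=|g|^2dz$ on the smooth complex points.

\begin{definition}
A family $X$ has \emph{order} $\alpha\in\R$ if there are a non-zero rational top-degree form $\omega$ on $X$ and a Borel function $\psi:\CC^m\to(0,\infty)$ with
\begin{equation}\label{eq:order}
\int_{X(\CC)}\jb x^{-2\alpha}\psi(b)\,|\omega|^2<\infty.
\end{equation}
It is \emph{$\theta$-small} if there are a closed set $W\subsetneq X$ and $C<\infty$ such that $|(X\setminus W)_b(N)|\le CN^\theta$ for all $b\in\Q^m$ and $N\in\N$.
\end{definition}

A family of order $\alpha$ also has every larger order. Fix a non-zero rational top-degree form $\beta$ on $B$, and write $\omega=\omega_b\wedge\beta$, where $\omega_b$ is a rational top-degree form along the fibers. By Fubini's theorem, a weight $\psi$ satisfying \eqref{eq:order} exists if and only if
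\begin{equation}\label{eq:fiberwise}
v(b):=\int_{X_b(\CC)}\jb x^{-2\alpha}|\omega_b|^2<\infty\quad\text{for almost every }b\in B(\CC).
\end{equation}
Indeed, given \eqref{eq:fiberwise}, take $\psi=\psi_0/(1+v)$ almost everywhere, where $\psi_0>0$ is integrable with respect to $|\beta|^2$.

\begin{theorem}\label{thm:small}
Assume \textup{(BL)}.
\begin{enumerate}
\item[(i)] Every family of order $-1$ is $0$-small.
\item[(ii)] Every family of order $\alpha\ge0$ is $(\alpha+\eps)$-small for every $\eps>0$.
\end{enumerate}
\end{theorem}

Call a family \emph{primitive} if its generic fiber is geometrically irreducible. Then there is a dense open set $B^\circ\subseteq B$ over which $X$ is flat with geometrically integral fibers. We let $X^{[\nu]}\subseteq\A^{s\nu}\times\A^m$ be the closure of
\[
\{(\bx,b):\ b\in B^\circ,\ \bx=(x^{(1)},\dots,x^{(\nu)})\in X_b^\nu\}.
\]
This is again a family with base $B$.

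\begin{lemma}\label{lem:operations}
Let $X$ be a family of order $\alpha$.
\begin{enumerate}
\item[(a)] Let $Y\subseteq X\times\A^l$ be closed and geometrically irreducible, and suppose that it dominates $X$. Then $Y$, as a family with parameters $(b,t)\in\A^{m+l}$, has order $\alpha$.
\item[(b)] If $X$ is primitive and $\alpha\ge0$, then $X^{[\nu]}$ has order $\nu\alpha$.
\item[(c)] Let $A\in\N$, and identify $\A^l$ with the space of polynomials $G(x)$ of degree at most $A$. Then the family
\[
X^\sharp:=\{(x,b,G,c):\ (x,b)\in X,\ G(x)=c\}\cong X\times\A^l,
\]
with parameters $(b,G,c)$, has order $\alpha-A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose coordinates $t'=(t_{i_1},\dots,t_{i_j})$ that form a transcendence basis of $\Q(Y)$ over $\Q(X)$. The projection $Y\to X\times\A^j$ is dominant and generically finite. Take the pullback of $\omega\wedge dt'$ and the weight $\psi(b)e^{-|t'|^2}$. The resulting integral over $Y(\CC)$ is a constant multiple of \eqref{eq:order}.

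(b) Take the product of $\nu$ copies of $\omega_b$. Since $\prod_i\jb{x^{(i)}}\le\jb\bx^\nu$, the integral in \eqref{eq:fiberwise} for $X^{[\nu]}$ and the exponent $\nu\alpha$ is at most $v(b)^\nu$.

(c) Take the form $\omega\wedge dG$ and the weight $\psi(b)e^{-|G|^2-|c|^2}$. If $\mathbf m(x)$ is the vector of all monomials of degree at most $A$, then
\[
\int_{\CC^l}e^{-|G|^2-|G(x)|^2}\,dG=\frac{\pi^l}{1+|\mathbf m(x)|^2}\lesssim\jb x^{-2A}.
\]
The claim follows from \eqref{eq:order} and Fubini's theorem.
\end{proof}

\subsection{The arithmetic input}
We use Abramovich's fibered power theorem \cite[Theorem 0.1]{A}: \emph{if $\mathcal X\to\mathcal B$ is a smooth projective family of positive-dimensional varieties of general type over an irreducible complex base, then some fibered power of $\mathcal X$ over $\mathcal B$ admits a dominant rational map to a positive-dimensional variety of general type.} The next lemma is the only place where (BL) enters.

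\begin{lemma}\label{lem:BL}
Assume \textup{(BL)}. Let $X$ be a primitive family of order $-1$ and positive relative dimension. Then, for some $\nu$, the rational points of $X^{[\nu]}$ are not Zariski dense.
\end{lemma}

\begin{proof}
Almost every $b\in B(\CC)$ is generic over $\Q$ and satisfies $\omega_b\ne0$ and \eqref{eq:fiberwise}. For such $b$, the forms $\omega_b,x_1\omega_b,\dots,x_s\omega_b$ are square integrable on a smooth projective model of $X_b$. A pole along a divisor is not square integrable, so these forms are holomorphic. Their ratios $x_1,\dots,x_s$ generate the function field, so the canonical map is birational onto its image. Thus the generic fiber of $X$ is of general type.

Resolve singularities and shrink the base. By the fibered power theorem, for some $\nu$ there is a dominant rational map $\varphi$ from $X^{[\nu]}$ to a positive-dimensional variety $V_0$ of general type.

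It remains to descend to $\Q$. By spreading out and specializing, we may take $\varphi$ and $V_0$ to be defined over a Galois number field. The conjugates of $\varphi$ together give a map over $\Q$ to the Weil restriction of $V_0$. Let $V$ be the closure of its image. Over $\CC$, this is a subvariety of a product of varieties of general type, and it dominates each factor. Such a subvariety is of general type. Indeed, by induction it suffices to consider two factors. The general fibers over the first factor then cover the second, so their components are points or are of general type, and Viehweg's additivity theorem for a base of general type \cite{V} applies.

By (BL), $V(\Q)$ is not dense in $V$. Hence $X^{[\nu]}(\Q)$ is not dense in $X^{[\nu]}$.
\end{proof}

\subsection{Selecting generic tuples}
\begin{lemma}\label{lem:select}
Let $X$ be a primitive family of order $\alpha$ and relative dimension $\delta\ge1$, and let $\theta\ge0$. Suppose that all families of order $\alpha$ and relative dimension less than $\delta$ are $\theta$-small. Let $\cH\in\Q[\bx,b]$ not vanish identically on $X^{[\nu]}$. Then there are a closed set $W\subsetneq X$ and $C<\infty$ such that each set $S=(X\setminus W)_b(N)$ satisfies $|S|\le CN^\theta$ or
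\begin{equation}\label{eq:tuples}
\#\{\bx\in S^\nu:\ (\bx,b)\in X^{[\nu]},\ \cH(\bx,b)\ne0\}\ge(|S|/2)^\nu.
\end{equation}
\end{lemma}

\begin{proof}
Identify $t\in\A^l$ with a polynomial $g_t(x)$ of degree at most $\deg\cH$. We claim that for every closed $Z\subseteq X\times\A^l$ there are a closed set $W_Z\subsetneq X$ and $C_Z<\infty$ such that
\begin{equation}\label{eq:sections}
\#\{x\in Z_{(b,t)}(N):\ (x,b)\notin W_Z\}\le C_ZN^\theta
\end{equation}
for all rational $(b,t)$ for which the fiber $Z_{(b,t)}$ has dimension less than $\delta$.

We use Noetherian induction, and may assume that $Z$ is geometrically irreducible. If $Z$ does not dominate $X$, let $W_Z$ be the closure of its image. If $Z$ has relative dimension at least $\delta$, then every non-empty fiber has dimension at least $\delta$, and there is nothing to prove. In the remaining case, $Z$ has order $\alpha$ by Lemma~\ref{lem:operations}(a), so it is $\theta$-small by hypothesis. This gives the bound outside a closed set $Z'\subsetneq Z$, and the induction hypothesis applies to $Z'$. The claim is proved.

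Now take $Z=\{(x,b,t):(x,b)\in X,\ g_t(x)=0\}$. Shrink $B^\circ$ so that $\cH(\cdot,b)\not\equiv0$ on $X_b^\nu$ for all $b\in B^\circ$. Let $W$ be the union of $W_Z$ and the part of $X$ over $B\setminus B^\circ$. Suppose that $|S|>2C_ZN^\theta$, so that in particular $b\in B^\circ$. We choose $x^{(1)},\dots,x^{(\nu)}\in S$ in turn, subject to
\begin{equation}\label{eq:nonvanishing}
\cH(x^{(1)},\dots,x^{(j)},\,\cdot\,,b)\not\equiv0\quad\text{on }X_b^{\nu-j}.
\end{equation}
Given the first $j-1$ points, there is $y\in X_b(\overline\Q)^{\nu-j}$ such that
\[
g(x):=\cH(x^{(1)},\dots,x^{(j-1)},x,y,b)
\]
does not vanish identically on $X_b$. Write $g=\sum_i\zeta_ig_i$, with $g_i\in\Q[x]$ and with the $\zeta_i\in\overline\Q$ linearly independent over $\Q$. Some $g_i$ does not vanish identically on $X_b$. Since $X_b$ is irreducible, $X_b\cap\{g_i=0\}$ has dimension less than $\delta$. By \eqref{eq:sections}, at least $|S|/2$ points $x\in S$ satisfy $g_i(x)\ne0$. Each of them has $g(x)\ne0$, and is therefore an admissible choice of $x^{(j)}$ in \eqref{eq:nonvanishing}. This proves \eqref{eq:tuples}.
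\end{proof}

\subsection{Proofs of Theorems~\ref{thm:small} and~\ref{thm:fibers}}
\begin{proof}[Proof of Theorem~\ref{thm:small}]
We first prove (i) for all families, and then (ii). In each case we induct on the relative dimension $\delta$. If $\delta=0$, the fibers have bounded cardinality outside a proper closed set.

Let $\delta\ge1$. We may assume that $X$ is primitive. To see this, let $\tau\in\Q(X)$ generate the algebraic closure of $\Q(B)$ in $\Q(X)$, and let $Y\subseteq X\times\A^1$ be the closure of the graph of $\tau$. Then $Y$ is a primitive family of relative dimension $\delta$, birational to $X$, and it has the same order by Lemma~\ref{lem:operations}(a). Outside a proper closed subset of $X$, the function $\tau$ is regular and takes boundedly many values on each fiber. So $X$ is $\theta$-small if $Y$ is.

(i) By Lemma~\ref{lem:BL}, there are $\nu$ and a polynomial $\cH$ that vanishes at every rational point of $X^{[\nu]}$, but not identically on $X^{[\nu]}$. Apply Lemma~\ref{lem:select} with $\theta=0$. The left side of \eqref{eq:tuples} is zero, so $|S|\le C$.

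(ii) Choose $\nu\ge2/\eps$ and put $A=\lceil\nu\alpha\rceil+1$. By Lemma~\ref{lem:operations}(b) and (c), the family $(X^{[\nu]})^\sharp\cong X^{[\nu]}\times\A^l$ has order $-1$. By (i), it is $0$-small. Its exceptional set lies in the zero set of a polynomial $\cH^\sharp(\bx,b,G)$ that does not vanish identically on $X^{[\nu]}\times\A^l$. Since $\Z^l$ is Zariski dense in $\A^l$, we can fix $G$ with integer coefficients such that $\cH:=\cH^\sharp(\cdot,\cdot,G)\not\equiv0$ on $X^{[\nu]}$.

For all rational $b$ and $c$, only $O(1)$ points $\bx\in X^{[\nu]}_b(N)$ satisfy $G(\bx)=c$ and $\cH(\bx,b)\ne0$. Moreover, $G$ takes $O(N^A)$ values at integer points with $|\bx|_\infty\le N$. So the left side of \eqref{eq:tuples} is $O(N^A)$. Lemma~\ref{lem:select} with $\theta=\alpha+\eps$ now gives
\[
|S|\lesssim N^{\alpha+\eps}+N^{A/\nu}\lesssim N^{\alpha+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
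We prove the conclusion for rational $t\in T\cap T'$ by Noetherian induction on the closed set $T'\subseteq\A^l$. We may assume that $T'$ is geometrically irreducible and meets $T$. Consider the family
\[
X=\{(x,t,h):\ t\in T',\ F(x,t)=h\}\cong\A^s\times T'
\]
with parameters $(t,h)$. Let $\beta$ be a non-zero rational top-degree form on $T'$, let $\psi_0>0$ be $|\beta|^2$-integrable, and let $v(t)$ be the integral in \eqref{eq:volume}. The form $dx\wedge\beta$ and the weight given almost everywhere by $e^{-\pi|h|^2}\psi_0(t)/(1+v(t))$ show that $X$ has order $\alpha$.

By Theorem~\ref{thm:small}, the required bound holds outside the zero set of a polynomial $H(x,t)$ that does not vanish identically on $\A^s\times T'$. If $H(\cdot,t)\ne0$, we clear denominators and are done. The remaining $t$ form a proper closed subset of $T'$, to which the induction hypothesis applies.
\end{proof}

\section{The complex singular integral of a polynomial curve}\label{sec:volume}
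Fix $1\le k_1<\dots<k_r=k$. A \emph{curve} now means a tuple $\gamma=(\gamma_1,\dots,\gamma_r)$ of polynomials with $\deg\gamma_j=k_j$. Put
\[
w:=D-r(r+1)/2\ge0.
\]
We have $w=0$ exactly when $k_j=j$ for all $j$. Call an integer $s$ \emph{admissible} if $s\ge D+1$, or if $s=D$ and $w\ge1$.

\begin{proposition}\label{prop:volume}
Let $\gamma$ be a curve with complex coefficients, let $s$ be admissible, and let $F(z)=\sum_{i=1}^s\pm\gamma(z_i)$ with any choice of signs. Then
\[
\int_{\CC^s}\jb z^{-2\alpha}e^{-\pi|F(z)|^2}\,dz<\infty\qquad\text{for every }\alpha>s-D.
\]
\end{proposition}

Apply Theorem~\ref{thm:fibers} with $t$ the vector of coefficients of $\gamma$, and $T$ the set where all leading coefficients are non-zero. We obtain the following.

\begin{corollary}\label{cor:reps}
Assume \textup{(BL)}. Let $s$ be admissible, fix $s$ signs, and let $\eps>0$. There are $C,\Delta\in\N$, depending only on $k,s,\eps$, such that for every curve $\gamma$ with integer coefficients there is a non-zero $H\in\Z[n_1,\dots,n_s]$ of degree at most $\Delta$ with
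\[
\#\Big\{n\in\Z^s:\ |n|_\infty\le N,\ \sum_{i=1}^s\pm\gamma(n_i)=h,\ H(n)\ne0\Big\}\le CN^{s-D+\eps}
\]
for all $h\in\Z^r$ and $N\in\N$.
\end{corollary}

\subsection{An oscillatory integral}
Fix a smooth $\phi:\CC\to[0,1]$ that equals $1$ for $|z|\le1$ and $0$ for $|z|\ge2$, and let $R\ge2$. For $g\in\CC[z]$ of degree at most $k$, put
\[
J(g):=\int_\CC\phi(z/R)\,e(\operatorname{Re}g(z))\,dz.
\]
Let $\rho(g)$ be the largest $\rho\in[1,R]$ for which some $x\in\CC$ with $|x|\le3R$ satisfies $|g^{(j)}(x)|\le\rho^{-j}$ for all $j\ge1$. If there is none, let $\rho(g)=1$.

\begin{lemma}\label{lem:osc}
We have $|J(g)|\lesssim_k\rho(g)^2\log R$.
\end{lemma}

\begin{proof}
This is trivial for constant $g$. Otherwise let $t(z)$ be the minimum of $R$ and the distance from $z$ to the zeros of $g'$. Take a Whitney partition of unity $(\chi_i)$ on $\{t>0\}$, with $\chi_i$ supported in the disc $B(x_i,t_i/2)$, where $t_i=t(x_i)$, and with $|\nabla^j\chi_i|\lesssim_j t_i^{-j}$. The discs that meet $\{|z|\le2R\}$ have $|x_i|\le3R$, and $O_k(1)$ of them have $t_i$ in any given dyadic range. Those with $t_i\le1$ contribute $O_k(1)$ to $J(g)$, and $O_k(\log R)$ others remain.

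For one of these, put $\Lambda=t_i|g'(x_i)|$. Factoring $g'$ shows that $|g'|\simeq\Lambda/t_i$ and $|g^{(j)}|\lesssim\Lambda t_i^{-j}$ on the disc, for $j\ge1$. Since $|\nabla\operatorname{Re}g|=|g'|$, the trivial estimate and two integrations by parts bound its contribution by $O(\rho_i^2)$, where $\rho_i=t_i/\max(1,\Lambda)$. Finally, $|g^{(j)}(x_i)|\lesssim\rho_i^{-j}$ for all $j\ge1$, so $\rho_i\lesssim\rho(g)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:volume}}
Constants here may depend on $\gamma$ and $s$. Let $1\le\rho\le R$, and let $\xi\in\CC^r$ satisfy $\rho(\xi\cdot\gamma)>\rho$. By Taylor's formula, there is $x\in\rho\Z[i]$ with $|x|\le4R$ and
\begin{equation}\label{eq:flat}
|\xi\cdot\gamma^{(j)}(x)|\lesssim\rho^{-j}\qquad(1\le j\le k).
\end{equation}
For fixed $x$, we bound the measure of the set of $\xi$ satisfying \eqref{eq:flat} in two ways. First, the matrix $(\gamma_l^{(k_j)}(x))_{j,l}$ is triangular with a constant non-zero diagonal. This gives the bound $O(\rho^{-2D})$.

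Second, the Wronskian $\det(\gamma_l^{(j)}(x))_{1\le j,l\le r}$ is a polynomial of degree exactly $w$. Indeed, its coefficient of $x^w$ is $\prod_lc_lk_l\prod_{l<l'}(k_{l'}-k_l)$, where $c_l$ is the leading coefficient of $\gamma_l$. For large $|x|$, this gives the bound $O(\rho^{-r(r+1)}|x|^{-2w})$.

Together these give $O(\rho^{-2D}(1+|x|/\rho)^{-2w})$ for all $x$. Let $\iota=1$ if $w=0$, and $\iota=0$ otherwise. Summing over $x$, we obtain
\begin{equation}\label{eq:flatmeasure}
|\{\xi\in\CC^r:\rho(\xi\cdot\gamma)>\rho\}|\lesssim\rho^{-2D}(R/\rho)^{2\iota}\log R.
\end{equation}

Now $e^{-\pi|F|^2}=\int_{\CC^r}e^{-\pi|\xi|^2}e(\operatorname{Re}\xi\cdot F)\,d\xi$ and $|J(-g)|=|J(g)|$. By Lemma~\ref{lem:osc} and \eqref{eq:flatmeasure},
\begin{align*}
\int_{|z|\le R}e^{-\pi|F(z)|^2}dz
&\le\int_{\CC^r}e^{-\pi|\xi|^2}|J(\xi\cdot\gamma)|^s\,d\xi\\
&\lesssim(\log R)^{s+1}\Big(1+\sum_{1\le\rho=2^j\le R}\rho^{2(s-D)}(R/\rho)^{2\iota}\Big)\\
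&\lesssim R^{2(s-D)}(\log R)^{s+2}.
\end{align*}
The last step uses $s-D\ge\iota$, which is the admissibility of $s$. Summation over dyadic $R$ completes the proof.\qed

\section{Applications to operators of Radon type on $\Z^d$}\label{sec:radon}
The group generated by the components of $P-P(0)$ has a basis $\gamma_1,\dots,\gamma_r$ in echelon form, with $\deg\gamma_j=k_j$. Thus $P=P(0)+L\gamma$ for an injective homomorphism $L:\Z^r\to\Z^d$. The transpose of $L$ maps $\T^d$ onto $\T^r$ and preserves Haar measure. Also, up to a translation, $M_N^P$ and $I^P_\lambda$ are direct sums of copies of $M_N^\gamma$ and $I_\lambda^\gamma$, indexed by the cosets of $L\Z^r$. Direct sums do not change $\ell^p\to\ell^q$ norms when $p\le q$.

We may therefore assume that $P=\gamma$ is a curve with integer coefficients, and we drop the superscripts. The multiplier of $M_N$ is
\[
m_N(\xi):=\frac1N\sum_{n=1}^Ne(\xi\cdot\gamma(n)).
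\]

\subsection{Restriction: proofs of Theorem~\ref{thm:restriction} and Corollary~\ref{cor:mean}}
By H\"older's inequality and the trivial bound for $q=\infty$, it suffices to prove \eqref{eq:restriction} for $q=2D$. If $w=0$, then $\gamma$ is the image of the moment curve under an injective integer affine map, and we quote \cite{BDG,W1}.

Let $w\ge1$ and $0<\eps<1$. Apply Corollary~\ref{cor:reps} with $s=D$ and all signs positive. Fix a prime $\pp$ with $\pp^\eps\ge2(\Delta+1)$. Let $\mathcal R_j$ be the least constant such that
\[
S(\xi):=\sum_{0\le n<\pp^j}a_ne(\xi\cdot\gamma(n))
\]
satisfies $\|S\|_{2D}\le\mathcal R_j\|a\|_2$ for all $a$ and all integer curves with degrees $k_1,\dots,k_r$. Clearly $\mathcal R_0=1$.

For $j\ge1$, write $S=\sum_{b=0}^{\pp-1}S_b$ according to the residue $b$ of $n$ modulo $\pp$. Dividing $H$ by the greatest common divisor of its coefficients, we may assume that $H$ is non-zero modulo $\pp$. Given $\xi$, let $\mathcal B$ consist of $\Delta+1$ residues with the largest values of $|S_b(\xi)|$. Then
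\[
|S(\xi)|\le(\Delta+1)\max_b|S_b(\xi)|+\pp\min_{b\in\mathcal B}|S_b(\xi)|.
\]
A non-zero polynomial of degree at most $\Delta$ over $\mathbb F_\pp$ cannot vanish on all of $\mathcal B^D$. Hence
\begin{equation}\label{eq:broadnarrow}
|S|\le(\Delta+1)\max_b|S_b|+\pp\max_{\substack{b_1,\dots,b_D\\ \pp\,\nmid\,H(b_1,\dots,b_D)}}\prod_{i=1}^D|S_{b_i}|^{1/D}.
\end{equation}

The curve $n\mapsto\gamma(b+\pp n)$ has the same degrees as $\gamma$. Therefore
\[
\big\|\max_b|S_b|\big\|_{2D}\le\Big(\sum_b\|S_b\|_{2D}^{2D}\Big)^{1/(2D)}\le\mathcal R_{j-1}\|a\|_2.
\]
In each product in \eqref{eq:broadnarrow}, every tuple $(n_1,\dots,n_D)$ that occurs satisfies $H(n)\ne0$. By Plancherel's theorem, the Cauchy--Schwarz inequality, and Corollary~\ref{cor:reps},
\[
\Big\|\prod_{i=1}^DS_{b_i}\Big\|_2^2
=\sum_{h\in\Z^r}\Big|\sum_{\substack{n_i\equiv b_i\\ \sum\gamma(n_i)=h}}a_{n_1}\cdots a_{n_D}\Big|^2
\le C\pp^{j\eps}\|a\|_2^{2D}.
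\]
There are at most $\pp^D$ such products. Consequently
\[
\mathcal R_j\le(\Delta+1)\mathcal R_{j-1}+C'\pp^{j\eps}\le\tfrac12\pp^\eps\mathcal R_{j-1}+C'\pp^{j\eps},
\]
where $C'$ depends only on $k$ and $\eps$. Hence $\mathcal R_j\lesssim\pp^{j\eps}$, which proves Theorem~\ref{thm:restriction}.

For Corollary~\ref{cor:mean}, let $\sigma$ and $s_0$ be as in Proposition~\ref{prop:major}. For $D\ge2$ we have $s_0\le2D$, so that proposition bounds the integral of $|m_N|^q$ over $\{|m_N|\ge N^{-\sigma}\}$ by $O(N^{-D})$. The integral over the complement is at most
\[
N^{-\sigma(q-2D)}\|m_N\|_{2D}^{2D}\lesssim N^{-\sigma(q-2D)-D+\eps}.
\]
Choosing $\eps=\sigma(q-2D)$ completes the proof.\qed

\subsection{An incidence estimate}
From now on $D\ge4$. For finite non-empty sets $E,F\subset\Z^r$, put
\begin{gather*}
\mathcal I:=\#\{(x,n):\ x\in E,\ 1\le n\le N,\ x+\gamma(n)\in F\}=N\langle M_N\one_E,\one_F\rangle,\\
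\Pi:=|E||F|,\qquad \mu:=\Pi N^{-2D},\qquad \delta:=\mathcal I/(N\Pi^{1/2}).
\end{gather*}

\begin{proposition}\label{prop:incidence}
Assume \textup{(BL)}, and let $s_1:=2D-3/2$. Then $\delta\lesssim N^{-1/2}+\mu^{1/(2s_1)}$.
\end{proposition}

\begin{proof}
Let $s=D+1$. We first show that
\begin{equation}\label{eq:walks}
\delta\lesssim N^{-1/2}+N^\eps\mu^{1/(2s)}.
\end{equation}
Replacing $\gamma$ by $-\gamma$ if necessary, assume $|E|\le|F|$. Take $H$ and $\Delta$ from Corollary~\ref{cor:reps} with alternating signs. If $\mathcal I\le8\Delta|F|$, then multiplying by the trivial bound $\mathcal I\le N|E|$ gives $\delta\lesssim N^{-1/2}$. Suppose that $\mathcal I>8\Delta|F|$.

Regard the pairs $(x,n)$ as edges, labeled by $n$, of a bipartite multigraph on $E$ and $F$. The edges at any vertex have distinct labels. Repeatedly delete vertices of $E$ of degree less than $\mathcal I/(4|E|)$, and vertices of $F$ of degree less than $\mathcal I/(4|F|)$. At most $\mathcal I/2$ edges are lost, so some vertex $x_0\in E$ survives.

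In the remaining graph, construct walks from $x_0$ with labels $n_1,\dots,n_s$ such that no polynomial $H(n_1,\dots,n_j,\cdot)$ is zero. At each step this forbids at most $\Delta$ labels. So there are at least $\mathcal I/(8|E|)$ choices at odd steps and at least $\mathcal I/(8|F|)$ at even steps. A walk ends at $x_0+\sum_i(-1)^{i-1}\gamma(n_i)$ and has $H(n)\ne0$. Thus each endpoint is reached $O(N^{s-D+\eps})$ times. The endpoint lies in $E$ if $s$ is even and in $F$ if $s$ is odd. In both cases, using $|E|\le\Pi^{1/2}$ in the first, we obtain
\[
\mathcal I^s\lesssim N^{s-D+\eps}\Pi^{(s+1)/2}.
\]
This proves \eqref{eq:walks}.

Next, $D\ge4$ implies $r\le D-2$, so the exponent in Proposition~\ref{prop:major} satisfies $s_0\le2D-2<s_1$. Split the integral
\[
\langle M_N\one_E,\one_F\rangle=\int_{\T^r}m_N\widehat{\one_E}\,\overline{\widehat{\one_F}}
\]
according to whether $|m_N|<N^{-\sigma}$. Where this holds, use Plancherel's theorem. Elsewhere, use H\"older's inequality with exponents $(s_1,2s_1',2s_1')$, Proposition~\ref{prop:major}, and the Hausdorff--Young bound $\|\widehat{\one_E}\|_{2s_1'}\le|E|^{1/2+1/(2s_1)}$. The result is
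\begin{equation}\label{eq:circle}
\delta\lesssim N^{-\sigma}+\mu^{1/(2s_1)}.
\end{equation}
Since $s<s_1$, for small $\eps$ we have
\[
\min\{N^{-\sigma},N^\eps\mu^{1/(2s)}\}\le N^{-\sigma(1-s/s_1)}\big(N^\eps\mu^{1/(2s)}\big)^{s/s_1}\le\mu^{1/(2s_1)}.
\]
Combining this with \eqref{eq:walks} and \eqref{eq:circle} proves the proposition.
\end{proof}

\subsection{Averages: proof of Theorem~\ref{thm:improving}}
Let $\theta=D/(2D-1)$ and $\kappa=\theta-1/2$. Then $2D\kappa=\theta$ and $\kappa<1/(2s_1)$. We have
\[
\delta\mu^{-\kappa}\lesssim
\begin{cases}
(\Pi/N)^{1/2-\kappa},&\Pi\le N,\\
(N/\Pi)^\kappa+\mu^{1/(2s_1)-\kappa},&N\le\Pi\le N^{2D},\\
\mu^{-\kappa},&\Pi\ge N^{2D}.
\end{cases}
\]
The three lines follow from $\mathcal I\le k\Pi$, Proposition~\ref{prop:incidence}, and $\delta\le1$, respectively. Denote the right side by $\Omega(\Pi)$. Then
\begin{equation}\label{eq:restricted}
\langle M_N\one_E,\one_F\rangle\lesssim N^{-\theta}\Pi^\theta\Omega(\Pi),\qquad\sum_{h\ge0}\Omega(2^h)\lesssim1.
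\end{equation}

Let $f,g\ge0$ be finitely supported. Enumerate $\Z^r$ so that the values $f^*(1),f^*(2),\dots$ of $f$ are non-increasing. Let $E_i$ consist of the points with ranks in $[2^i,2^{i+1})$, and put $u_i=2^{i\theta}f^*(2^i)$. Then
\[
f\le\sum_{i\ge0}2^{-i\theta}u_i\one_{E_i},\qquad |E_i|=2^i,\qquad\|u\|_{1/\theta}\lesssim\|f\|_{1/\theta}.
\]
Define $F_j$ and $v_j$ in the same way from $g$. By \eqref{eq:restricted}, the Cauchy--Schwarz inequality, and $1/\theta<2$,
\[
\langle M_Nf,g\rangle\lesssim N^{-\theta}\sum_{h\ge0}\Omega(2^h)\sum_{i+j=h}u_iv_j
\lesssim N^{-\theta}\|f\|_{1/\theta}\|g\|_{1/\theta}.
\]

This is the upper bound in \eqref{eq:improving} at $(1/p,1/q')=(\theta,\theta)$. At $(1,0)$, $(0,1)$, and $(1,1)$ we have the trivial bounds $1$, $1$, and $k/N$. The point $(\theta,\theta)$ divides the triangle with these vertices into three triangles. On them, the Riesz--Thorin theorem gives the decay exponents $D(1/p-1/q)$, $1/p$, and $1/q'$. This proves the upper bound.

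For the lower bound, $\|M_N\one_{\{0\}}\|_q\ge N^{-1/q'}$, and the same test for the adjoint gives $N^{-1/p}$. Finally, choose $A=A(\gamma)$ such that $|\gamma_j(n)|\le An^{k_j}$ for $n\ge1$. Let $f$ be the indicator of the box $\{|x_j|\le2AN^{k_j}\}$. Then $M_Nf=1$ on the box $\{|x_j|\le AN^{k_j}\}$, so $\|M_Nf\|_q\gtrsim_\gamma N^{-D(1/p-1/q)}\|f\|_p$.\qed

\subsection{Proofs of Corollaries~\ref{cor:frac} and~\ref{cor:jump}}
For $f\ge0$,
\begin{equation}\label{eq:dyadic}
\sup_NN^{1-\lambda}M_Nf\le I_\lambda f\lesssim\sum_{N\in\{1,2,4,\dots\}}N^{1-\lambda}M_Nf.
\end{equation}
If $I_\lambda$ is bounded, the box example gives the first condition in \eqref{eq:frac}. The kernel must belong to $\ell^{p'}$ and to $\ell^q$, which gives the other two.

Conversely, assume \eqref{eq:frac}. If the first inequality is strict, then $\eta(p,q)>1-\lambda$, and we sum \eqref{eq:dyadic} using Theorem~\ref{thm:improving}. The remaining pairs $(x,y)=(1/p,1/q')$ form the open segment
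\[
D(x+y-1)=1-\lambda<\min(x,y),
\]
on which $1<p<q<\infty$. For small $\tau>0$, Theorem~\ref{thm:improving} at the points $(x,y)\pm(\tau,\tau)$ gives
\[
N^{1-\lambda}\langle M_N\one_E,\one_F\rangle\lesssim|E|^x|F|^y\min\{\Pi N^{-2D},\Pi^{-1}N^{2D}\}^\tau.
\]
The sum over dyadic $N$ is $O(|E|^x|F|^y)$. Thus $I_\lambda$ is of restricted weak type at every point of the segment. Since $p<q$, Marcinkiewicz interpolation along the segment gives the strong type. This proves Corollary~\ref{cor:frac}.

For Corollary~\ref{cor:jump}, put $P^-(n)=P(-n)$. Both choices of $T_n$ satisfy
\[
\sum_{N\le n<2N}|T_{n+1}f-T_nf|\lesssim M_{2N}^P|f|+M_{2N}^{P^-}|f|.
\]
Apply Theorem~\ref{thm:improving} at the scales $2^jN$ and sum, using $\eta(p,q)>0$.\qed

\appendix
\section{Large values of Weyl sums}\label{sec:weyl}
This appendix does not use (BL). The argument is modeled on the treatment of the singular series and singular integral in \cite[Chapters 1 and 2]{ACK}. We arrange it so that the coefficients of $\gamma$ play no role.

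\begin{proposition}\label{prop:major}
Let $s_0:=\max(D+2,2r+2)$. There is $\sigma=\sigma(k)>0$ such that, for every curve $\gamma$ with integer coefficients and every $q>s_0$,
\[
\int_{\{\xi\in\T^r:\ |m_N(\xi)|\ge N^{-\sigma}\}}|m_N(\xi)|^q\,d\xi\lesssim_{k,q}N^{-D}.
\]
\end{proposition}

\subsection{Complete sums}
Let $e_\pp(y)=e(\{y\}_\pp)$, where $\{y\}_\pp$ is the fractional part of $y\in\Q_\pp$. Fix $g\in\Q[x]$ of degree at most $k$. For a ball $B=x_0+\pp^l\Z_\pp\subseteq\Z_\pp$, let $t(B)$ be the least integer $t\ge0$ such that
\[
\pp^t\big(g(x_0+\pp^ly)-g(x_0)\big)\in\Z_\pp[y].
\]
This does not depend on the choice of the center $x_0$.

\begin{lemma}\label{lem:padic}
There is a ball $B=x_0+\pp^l\Z_\pp\subseteq\Z_\pp$ with $t(B)\le1$ such that
\[
\Big|\int_{\Z_\pp}e_\pp(g(x))\,dx\Big|\lesssim_k\pp^{-l-t(B)/2}.
\]
\end{lemma}

\begin{proof}
Let $\pp^{\tau_0}$ be the largest power of $\pp$ not exceeding $k$, and put $t_0=2\tau_0+1$. Suppose that $t=t(B)>t_0$. Write $g(x_0+\pp^ly)-g(x_0)=\pp^{-t}h(y)$ and $h'=\pp^\tau h_1$, where $h,h_1\in\Z_\pp[y]$ are non-zero modulo $\pp$. Then $\tau\le\tau_0$, so $t\ge2\tau+2$, and
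\[
h(y+\pp^{t-\tau-1}z)\equiv h(y)+\pp^{t-1}h_1(y)z\pmod{\pp^t}.
\]
Averaging over $z$ shows that a class $y\equiv y_0\pmod\pp$ contributes nothing unless $\pp\mid h_1(y_0)$. In that case $h_1$ has a root in $\overline\Q_\pp$ at distance less than $1$ from $y_0$, and the corresponding sub-ball has a smaller value of $t$.

Starting from $\Z_\pp$, subdivide in this way until $t\le t_0$ on every retained ball. Unless no subdivision occurs, each final ball $x_0+\pp^l\Z_\pp$ has a root $\zeta$ of $g'$ with $|\zeta-x_0|_\pp<\pp^{1-l}$. By the ultrametric inequality, two disjoint balls cannot share such a root. So there are at most $k$ final balls.

If there are none, the integral vanishes and any sufficiently small ball will do. Otherwise take the final ball $B$ with the largest contribution. If $\pp>k$, then $t(B)\le1$, and this contribution is at most $k\pp^{-l-t(B)/2}$ by Weil's bound. If $\pp\le k$, use the trivial bound $\pp^{-l}$, and replace $B$ by a sub-ball of radius $\pp^{-l-t_0}$, on which $t=0$. This costs a factor $\pp^{t_0}\le k^3$.
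\end{proof}

\subsection{Proof of Proposition~\ref{prop:major}}
We may assume that $N$ is large in terms of $k$. By dyadic summation, it suffices to prove, for all small $\eps>0$, that
\begin{equation}\label{eq:levelset}
|\{\xi\in\T^r:|m_N(\xi)|\ge1/\lambda\}|\lesssim\lambda^{s_0+O_k(\eps)}N^{-D}\qquad(2\le\lambda\le N^\sigma).
\end{equation}

Let $\xi\in\R^r$ satisfy $|m_N(\xi)|\ge1/\lambda$, and put $g=\xi\cdot\gamma$. We use the inverse form of Weyl's inequality, see \cite[Proposition 4.3]{GT}. It gives $C_0=C_0(k)\ge1$ and an integer $1\le Q\le\lambda^{C_0}$ such that
\[
g=g(0)+g_1+g_2,\qquad Qg_1\in\Z[x],\qquad g_2(x)=\sum_{j=1}^k\beta_jx^j,\qquad|\beta_j|\le\lambda^{C_0}N^{-j}.
\]
Splitting the sum into classes modulo $Q$, we obtain
\[
|m_N(\xi)|=|GJ|+O(\lambda^{2C_0}/N),
\]
where, by the Chinese remainder theorem,
\[
G=\prod_{\pp\mid Q}\int_{\Z_\pp}e_\pp(g_1(x))\,dx,\qquad J=\int_0^1e(g_2(Ny))\,dy.
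\]
With $\sigma=1/(2C_0+2)$, it follows that $|GJ|\ge1/(2\lambda)$.

For each $\pp\mid Q$, Lemma~\ref{lem:padic} applied to $g_1$ gives a ball with parameters $l_\pp\ge0$ and $t_\pp\in\{0,1\}$. Put $u=\prod\pp^{l_\pp}$ and $v=\prod\pp^{t_\pp}$. By the divisor bound, $|G|\lesssim\lambda^\eps u^{-1}v^{-1/2}$. Moreover, all integers $x$ in one residue class modulo $u$ satisfy
\begin{equation}\label{eq:integral}
v\big(g_1(x+uy)-g_1(x)\big)\in\Z[y].
\end{equation}

Let $z$ be the least positive integer for which some $x_0\in[0,N]$ satisfies $|g_2^{(j)}(x_0)|\le(z/N)^j$ for all $j\ge1$. Then $|J|\lesssim1/z$. Indeed, if $z\ge2$, we can cut $[0,N]$ into $O_k(1)$ intervals, on each of which $g_2'$ is monotone and $|g_2^{(j)}|\ge((z-1)/N)^j$ for one fixed $j$. Van der Corput's lemma then applies. Altogether,
\begin{equation}\label{eq:uvz}
uzv^{1/2}\le\Lambda:=C_{k,\eps}\lambda^{1+\eps}.
\end{equation}
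Taking $\eps=1$ here shows that $uz\le N$.

The set $\mathcal X(u,z):=\{\lfloor iN/z\rfloor+b:0\le i\le z,\ 0\le b<u\}$ has at most $2uz$ elements. It contains an $x$ that satisfies \eqref{eq:integral} and $|x-x_0|\le3N/z$. By Taylor's formula, $|g_2^{(j)}(x)|\lesssim(z/N)^j$ for all $j\ge1$. Hence
\begin{equation}\label{eq:cell}
\big\|vu^{k_j}\,\xi\cdot\gamma^{(k_j)}(x)/k_j!\big\|\lesssim v(uz/N)^{k_j}\qquad(1\le j\le r).
\end{equation}

For fixed $u,v,x$, the linear forms in $\xi$ on the left of \eqref{eq:cell} have a triangular integer matrix with non-zero diagonal. They therefore define a measure-preserving endomorphism of $\T^r$. So the set defined by \eqref{eq:cell} has measure $O(v^r(uz)^DN^{-D})$, whatever the coefficients of $\gamma$ are. Summing over $x\in\mathcal X(u,z)$ and over all $u,v,z$ satisfying \eqref{eq:uvz}, we bound the left side of \eqref{eq:levelset} by a constant times
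\[
N^{-D}\sum_{v\le\Lambda^2}v^r\sum_{uz\le\Lambda v^{-1/2}}(uz)^{D+1}
\lesssim N^{-D}\Lambda^{D+2+\eps}\sum_{v\le\Lambda^2}v^{r-1-D/2}
\lesssim N^{-D}\Lambda^{s_0+2\eps}.
\]
This proves \eqref{eq:levelset}.\qed

\end{document}
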